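\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\Lk}{\mathcal{L}_k}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title{Quantifier depth, quantifier alternation, and the Weisfeiler-Leman algorithm without counting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every fixed $k\ge3$, we determine the worst-case quantifier depth needed to distinguish two $n$-vertex graphs in $k$-variable first order logic. It is $\Theta((n/\log n)^{k-1})$. The upper bound holds for all relational structures. The lower bound holds for simple uncolored graphs, and already for the number of quantifier alternations. The lower bounds in the literature are $\Omega(n^{(k-1)/2})$ for the depth and $\Omega(\log n)$ for the alternations.

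The main tool is a construction of graphs whose $(k-1)$-cliques carry hidden labels and which satisfy all $k$-variable extension axioms consistent with a local rule on these labels. The construction needs only logarithmically many vertices in each color class.
\end{abstract}

\section{Introduction}

Suppose that two graphs with $n$ vertices can be distinguished in $\Lk$, first order logic with $k$ variables. How deeply must the quantifiers of a distinguishing sentence be nested? The question is central to the study of finite-variable logics begun by Immerman~\cite{Imm}. Depth $\bigO(n^{k-1})$ always suffices, because each useful level of quantifiers refines a partition of the $(k-1)$-tuples.

For the logic with counting quantifiers, this refinement is the $(k-1)$-dimensional Weisfeiler-Leman (WL) algorithm, and the trivial exponent is too large. Lichter, Ponomarenko, and Schweitzer~\cite{LPS} used semisimple algebras to prove a bound of $\bigO(n\log n)$ for $k=3$. They asked whether their approach extends to more variables, and whether it extends to logic without counting. It does extend to more variables~\cite{GLN}, and D\"oring and Neuen~\cite{DN} recently obtained the bound $\bigO(n^{k-2})$ for all $k\ge3$. For $\Lk$ itself, the literature places the exponent between $(k-1)/2$ and $k-1$. We determine the order of growth for every $k\geq 3$, including the logarithmic factors.

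\begin{theorem}\label{thm:main}
Let $k\ge3$ be fixed.
\begin{enumerate}
\item[(a)] If $\Lk$ distinguishes two relational structures with at most $n$ elements, then it does so by a sentence of quantifier depth $\bigO((n/\log n)^{k-1})$.
\item[(b)] For all large $n$ there are two simple uncolored graphs with $n$ vertices that $\Lk$ distinguishes, but only by sentences with $\Omega((n/\log n)^{k-1})$ quantifier alternations.
\end{enumerate}
\end{theorem}

So the worst-case depth and the worst-case alternation number are both $\Theta((n/\log n)^{k-1})$. Comparing with~\cite{DN}, counting quantifiers lower the exponent of the worst-case depth for every $k\ge3$. In algorithmic terms, the theorem concerns the \emph{count-free} WL algorithm, which collects sets of colors instead of multisets.

\begin{corollary}\label{cor:wl}
For fixed $d\ge2$, the largest iteration number of the count-free $d$-dimensional WL algorithm on a pair of $n$-vertex graphs is $\Theta((n/\log n)^d)$.
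\end{corollary}

\subsection{Our technique}

Put $d=k-1$. For the upper bound, observe that a class of $d$-tuples can split into parts of size $\Omega(\log^d n)$ only $\bigO((n/\log n)^d)$ times. A smaller part has a small two-dimensional section. Such a section makes two vertex sets definable from one another, and both sets come from a short list. These events form the edges of a forest, so there are few of them.

For the lower bound, we divide the vertices into $d$ blocks, each consisting of about $n/\log n$ layers. A choice of one layer per block is the state of a $d$-digit counter. Every clique with one vertex per block carries a label from $\{-1,0,1\}$, which is not part of the graph. Labels of neighboring cliques obey a local rule. The two graphs differ in the label permitted in the last state of the counter. They can be distinguished by passing label information through all states, at the cost of one alternation for almost every step.

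The difficulty is to exclude every faster method. We do so by making the graphs \emph{generic}: any one-vertex extension of at most $d$ vertices that respects the rule actually occurs. Independent random edges do not achieve this, since the rule forbids certain labeled $(d+1)$-cliques. Instead, each vertex carries a short program that selects its neighbors and may inspect their programs. This self-reference lets the supply of witnesses close up after $\bigO(\log n)$ vertices per layer.

\subsection{Related work}

F\"urer~\cite{Fur} proved a linear lower bound on the depth. Berkholz and Nordstr\"om~\cite{BN} obtained $n^{\Omega(k/\log k)}$ for relational structures, and Grohe, Lichter, and Neuen~\cite{GLN} obtained $n^{\Omega(k)}$. The bound $\Omega(n^{(k-1)/2})$ for graphs is due to Grohe, Lichter, Neuen, and Schweitzer~\cite{GLNS}. All these bounds also hold with counting, so arguments of this sort cannot pass $n^{k-2}$.

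Kiefer and Schweitzer~\cite{KS} proved the upper bound $\bigO(n^2/\log n)$ for $k=3$, with and without counting. The separation of large from small classes, and the enumeration of subsets of small classes, come from their work. Berkholz, Krebs, and Verbitsky~\cite{BKV} studied the alternation number and proved a linear lower bound for $k=2$ and a logarithmic one for $k\ge3$. Berkholz~\cite{Ber} used counters to obtain tight depth bounds for the existential-positive fragment.

Extension axioms are familiar from Fagin's proof of the zero-one law~\cite{Fag}. The difficulty of satisfying them in finite graphs with forbidden cliques is discussed by Cherlin~\cite{Che}. Our cyclic arrangement of witnesses follows an idea used by Gr\"adel, Kolaitis, and Vardi~\cite{GKV} for two-variable logic.

\section{Preliminaries}

Throughout, $k\ge3$ is fixed, $d=k-1$, and implied constants depend only on $k$. We write $[m]=\{1,\dots,m\}$, and $\log$ is the binary logarithm. Graphs are finite, simple, and undirected. Structures are finite and have a finite relational signature.

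The logic $\Lk$ consists of the first order formulas in $k$ variables, which may be quantified repeatedly. The \emph{depth} of a formula is its largest number of nested quantifiers. Its \emph{alternation number} is the largest number of changes between $\exists$ and $\forall$ along a branch of its negation normal form. The alternation number is at most the depth.

For a binary relation $P$, the \emph{row} of $P$ at $y$ is $P(y)=\{x\mid(y,x)\in P\}$. A \emph{section} of a set $P\subseteq V^d$ is a binary relation obtained by fixing all but two coordinates.

\section{The Count-Free Weisfeiler-Leman Refinement}

This section collects standard facts, for which see~\cite{Imm,Otto,BKV}.

Fix two structures. We consider tuples that lie entirely in one of them. Write $\bar u\equiv_t\bar v$ if $\bar u$ and $\bar v$ satisfy the same $\Lk$ formulas of depth at most $t$. Every class of $\equiv_t$ is defined by one such formula. Let $\chi_t$ be the partition of the $d$-tuples into these classes.

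The count-free $d$-dimensional WL algorithm computes the partitions $\chi_t$. It starts with atomic types. The class of $\bar u$ in $\chi_{t+1}$ is given by the set of all records consisting of the atomic type of $(\bar u,v)$ and the $\chi_t$-classes of its $d$-element subtuples, as $v$ ranges over the structure. The \emph{iteration number} is the least $R$ with $\chi_R=\chi_{R+1}$. All later partitions equal $\chi_R$. If $\Lk$ distinguishes the structures, then no class of $\chi_R$ meets both, and so a sentence of depth at most $R+d$ distinguishes them.

In the \emph{$k$-pebble game}, there are $k$ pairs of pebbles. In each round Spoiler lifts a pair and puts one of its pebbles on an element of either structure. Duplicator puts the other pebble on the other structure. She loses if the pebbles do not define a partial isomorphism. A distinguishing $\Lk$ sentence with alternation number $a$ gives Spoiler a winning strategy in which he changes the structure he plays in at most $a$ times.

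\section{Iteration Number of the Count-Free Refinement}

Part (a) of Theorem~\ref{thm:main} follows from the next statement.

\begin{theorem}\label{thm:upper}
On two structures with at most $n$ elements, the iteration number is $\bigO((n/\log n)^d)$.
\end{theorem}

Assume that $n$ is large, and put
\[q=(\ln n)^2/16,\qquad h=\lceil2\log n\rceil+5.\]
A \emph{new class} of round $t$ is a class of $\chi_{t+1}$ that is not a class of $\chi_t$. Round $t$ is \emph{quiet} if $\equiv_t$ and $\equiv_{t+h}$ agree on $(d-1)$-tuples. Since there are at most $2n^{d-1}$ such tuples, at most $2hn^{d-1}$ rounds are not quiet.

We need two lemmas. The first is a standard use of entropy.

\begin{lemma}\label{lem:section}
Every nonempty $P\subseteq V^d$ has a nonempty section of size at most $|P|^{2/d}$.
\end{lemma}
\begin{proof}
Let $(X_1,\dots,X_d)$ be uniform on $P$, and let $\eta_i=H(X_i\mid X_1,\dots,X_{i-1})$. These numbers sum to $\log|P|$. Choose $i<j$ with $\eta_i+\eta_j\le\frac2d\log|P|$. The entropy of $(X_i,X_j)$ given all other coordinates is at most $\eta_i+\eta_j$. It is also a weighted average of the logarithms of the sizes of nonempty sections.
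\end{proof}

\begin{lemma}\label{lem:small}
Fix one of the two structures, two coordinates, and values $\bar w$ for the other $d-2$ coordinates. There are at most $3hn^{3/2}$ quiet rounds in which the corresponding section of some new class is nonempty and has size at most $q$.
\end{lemma}
\begin{proof}
Let $V$ be the universe. Call a binary relation on $V$ \emph{$t$-definable} if it is defined by an $\Lk$ formula of depth at most $t$ with parameters $\bar w$. Three variables remain besides the parameters. Hence, if $P$ and $P'$ are $t$-definable, then their composition and the relation $\{(y,y')\mid P(y)=P'(y')\}$ are $(t+1)$-definable.

A \emph{fiber} is a class of the equivalence relation $(\bar w,y)\equiv_t(\bar w,y')$ on $V$, for some $t$. Any two fibers are nested or disjoint, so there are at most $2n$ fibers.

Let $t$ be a round as in the statement. Let $P_t$ be the small section, and let $C_t\supseteq P_t$ be the section of the class of $\chi_t$ that was split. By quietness, the projections $Y$ and $X$ of $P_t$ to its first and second coordinate are fibers. Transposing if necessary, assume $|X|\le|Y|\le q$. Choose $y_t\in Y$ with a smallest row, and put
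\[A_t=P_t(y_t),\qquad B_t=\{y\mid P_t(y)=A_t\}.\]
Some tuple of the old class lies outside the new class. By quietness, $(\bar w,y_t)$ also extends to such a tuple, so $A_t\subsetneq C_t(y_t)$. A $t$-definable relation that meets $C_t$ contains it. Therefore
\begin{equation}\label{eq:new}
\text{no $t$-definable relation has row $A_t$ at $y_t$.}
\end{equation}

\emph{There are at most $2n^{3/2}$ different sets $A_t$.}
The set $A_t$ is a subset of a fiber $X$ and has size at most $q/|X|$. Write $|X|=r\sqrt q$. If $r\le1$, there are at most $2^{\sqrt q}$ such subsets. If $r>1$, the binomial theorem bounds their number by
\[(1+r^{-2})^{|X|}\,r^{2q/|X|}\le\exp\Bigl(\sqrt q\,\frac{1+2\ln r}{r}\Bigr)\le e^{2\sqrt q}=\sqrt n.\]
Now sum over the fibers.

\emph{There are at most $n^{3/2}$ different sets $B_t$.}
The set $B_t$ is a class of the equivalence relation $E$ on $Y$ given by equality of rows of $P_t$. This relation is $(t+2)$-definable, so it is a union of classes of the partition of $Y^2$ induced by $\chi_{t+2}$. Let $E_0$ be equality on $Y$. While $E_i\ne E$, choose one of these classes that is contained in $E$ but not in $E_i$. Let $E_{i+1}$ be the equivalence relation generated by the classes chosen so far.

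By repeated squaring, each $E_i$ is $(t+2+\lceil\log q\rceil)$-definable. The property $E_{i+1}(y)\ne E_i(y)$ holds for some $y\in Y$, and so by quietness for all $y\in Y$. Thus each step at least halves the number of classes, and there are at most $\log q$ steps. Over all times, $Y^2$ carries at most $q^2$ different partitions. The number of possible sets $B_t$ is therefore at most
\[2n\cdot q^2\cdot(q^2+1)^{\log q}\cdot q\le n^{3/2}.\]

Now consider only the rounds in one residue class modulo $h$. Form a bipartite multigraph with the sets $B_t$ on one side, the sets $A_t$ on the other, and an edge $B_tA_t$ for each round. It has at most $3n^{3/2}$ nodes, so it suffices to show that it is a forest.

Suppose it has a cycle, and let $t$ be the latest round on it. The rest of the cycle is a path of rounds $t_1,\dots,t_\ell\le t-h$, with $\ell$ odd and
\[B_t=B_{t_1},\quad A_{t_1}=A_{t_2},\quad B_{t_2}=B_{t_3},\quad\dots,\quad A_{t_\ell}=A_t.\]
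For odd $i<\ell$ let $\Lambda_i=\{(y,y')\mid P_{t_i}(y)=P_{t_{i+1}}(y')\}$. Its row at every $y\in B_{t_i}$ is $B_{t_{i+1}}$. Hence the composition of $\Lambda_1,\Lambda_3,\dots,\Lambda_{\ell-2},P_{t_\ell}$ has row $A_t$ at $y_t$. Composing along a balanced binary tree defines it with depth at most $t-h+2+\lceil\log\ell\rceil\le t$. This contradicts~\eqref{eq:new}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Call a class of any $\chi_t$ \emph{large} if it has more than $q^{d/2}$ tuples. Under inclusion the large classes form a forest with at most $2n^d/q^{d/2}$ leaves. Each round before stabilization in which all new classes are large gives a different branching node. So there are at most $2n^d/q^{d/2}=\bigO((n/\log n)^d)$ such rounds.

In every other round before stabilization, Lemma~\ref{lem:section} gives a new class with a nonempty section of size at most $q$. There are $\bigO(n^{d-2})$ ways to place a section. By Lemma~\ref{lem:small}, only $\bigO(n^{d-1/2}\log n)$ of these rounds are quiet. Only $\bigO(n^{d-1}\log n)$ rounds are not quiet.
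\end{proof}

\section{Generic Graphs with Hidden Labels}

\subsection{Layers and Configurations}

Let $M$ be a large multiple of $4$ and let $\eps\in\{-1,1\}$. For $j\in[d]$, \emph{block} $j$ consists of the \emph{layers} $(j,0),\dots,(j,M)$. Block $1$ has two further layers, $(1,-1)$ and $(1,M+1)$.

Two layers of one block are \emph{joined} if they are consecutive. Layers $(j,i)$ and $(j',i')$ with $j<j'$ are \emph{joined} if all of the following implications hold:
\begin{align*}
i'\equiv1\pmod4&\ \Rightarrow\ i=M,& i=-1&\ \Rightarrow\ i'=0,\\
i'\equiv3\pmod4&\ \Rightarrow\ i=0,& i=M+1&\ \Rightarrow\ i'=M.
\end{align*}
A \emph{position} is a tuple $(i_1,\dots,i_d)$ such that the layers $(j,i_j)$ are pairwise joined. The positions form a reflected Gray code with gaps between its passes.

\begin{lemma}\label{lem:path}
In the grid $\mathbb Z^d$, the positions form an induced path $p_0,\dots,p_e$ from $(-1,0,\dots,0)$ to $(M+1,M,\dots,M)$. At least $M(M/2)^{d-1}$ of its steps change the first coordinate.
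\end{lemma}
\begin{proof}
First omit the two further layers. We show by induction on $j$ that the tuples of pairwise joined layers from the first $j$ blocks form an induced path from $(0,\dots,0)$ to $(M,\dots,M)$. This is clear for $j=1$. Each even value of the next coordinate gives a copy of the path. Each odd value gives a single point that connects the two adjoining copies, alternately at their last and at their first points. Since $4$ divides $M$, the new path ends at $(M,\dots,M)$. Each induction step multiplies the number of steps in the first coordinate by $M/2+1$. The two further layers add just $p_0$ and $p_e$.
\end{proof}

We call a step \emph{soft} if it changes the first coordinate, and \emph{rigid} otherwise. Each layer $L$ has a set $C(L)$ of \emph{values}:
\[
C(1,-1)=\{1\},\qquad C(1,M+1)=\{\eps\},\qquad C(1,i)=\{-1,0,1\}\quad(0\le i\le M),
\]
and $C(j,i)=\{0\}$ for $j\ge2$. The \emph{default} value of $L$ is $0$ if $0\in C(L)$, and the only value otherwise.

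A \emph{layered graph} is a graph whose vertices are assigned to layers so that edges run only between joined layers. A \emph{facet} is a clique with exactly one vertex in each block. Its layers form a position. Two facets are \emph{neighbors} if their union is a clique of size $d+1$. Their positions then differ by one step of the path.

A \emph{configuration} is a layered graph with a \emph{label} $\lambda(F)$ for each facet $F$, subject to the following rules.
\begin{itemize}
\item The label $\lambda(F)$ is a value of the layer of the block-$1$ vertex of $F$.
\item Neighbors across a rigid step have equal labels.
\item Neighbors across a soft step have labels that differ by at most $1$.
\end{itemize}
A configuration $G$ is \emph{generic} if the following holds for every set $W$ of at most $d$ vertices. Whenever the configuration induced on $W$ is extended by one new vertex to a configuration, some vertex of $G$ outside $W$ realizes this extension, with the same layer, edges, and labels.

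\begin{theorem}\label{thm:generic}
For both choices of $\eps$ there is a generic configuration with $\bigO(M\log M)$ vertices.
\end{theorem}

The rest of the section proves this theorem. We first define a layered graph from all possible programs, and then keep the programs that admit consistent labels.

\subsection{The Program Graph}

Witnesses will be arranged along the following digraph. Such digraphs were first obtained by Anbalagan et al.~\cite{AHL}. We include a short proof by truncated terms, a device familiar from finite model constructions such as~\cite{BGO}.

\begin{lemma}\label{lem:ranks}
There is a finite digraph $\Gamma$ without closed walks of length $1$, $2$, or $3$ in which any $d$ or fewer vertices have a common in-neighbor.
\end{lemma}
\begin{proof}
Let the complete ordered $d$-ary tree of depth $3$ have $r$ nodes. The vertices of $\Gamma$ are its labelings by $[r]$ in which the root label occurs only once. Put $\gamma\to\delta$ if $\delta$, cut off below depth $2$, is the subtree of $\gamma$ at some child of the root. A walk of length $\ell\le3$ from $\gamma$ to $\delta$ places the root label of $\delta$ at depth $\ell$ in $\gamma$, so it is not closed. For a common in-neighbor, hang the truncated trees below a root with an unused label.
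\end{proof}

We call the vertices of $\Gamma$ \emph{ranks}. The \emph{kind} of a layer $(j,i)$ records $j$, the residue $i\bmod4$, and which of $-1,0,M,M+1$ equals $i$, if any. There are $\bigO(1)$ kinds. Kinds determine the value sets, and they determine whether layers of different blocks are joined. Joined layers have different kinds.

A \emph{tag} is a pair $c=(c_0,c_1)\in\{-1,0,1,\bot\}^2$. It \emph{lies in sheet} $s\in\{0,1\}$ if $c_s\ne\bot$, and then $c_s$ is its value in that sheet. The tag $(\bot,\bot)$ is \emph{blank}. Two tags \emph{meet} if they lie in a common sheet and their values differ by at most $1$ in every common sheet.

\paragraph{Vertices.}
Let $b=\Theta(\log M)$ and constants $K,N$ be as specified below. A \emph{program} consists of a rank, a \emph{home block}, and $d$ lists of $K$ \emph{tests} each, with one tag for each list. A \emph{cluster} is a pair $\alpha=(\kappa,P)$ of an \emph{index} $\kappa\in[b]$ and a program $P$. In each layer $L$, the cluster has one vertex for each nonblank tag with values in $C(L)$, except that tags lying in both sheets are used only in the home block. Let $V$ be the set of all these vertices. A vertex inherits the index, program, and rank of its cluster.

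\paragraph{Names and tests.}
Each vertex has a \emph{name} in $\{0,1\}^N$. Its first $N_0$ bits form the \emph{header}. They encode, in fixed fields, the kind of the layer, the tag of the vertex, and the rank, home block, and $d$ tags of the program. The number $N_0$ depends only on $d$. Then follow $dK$ fields of $\mu$ bits that encode the tests of the program, and padding. The index and the exact layer are not encoded.

A test is evaluated on a vertex $u$ relative to an index $\kappa$. The tests are the following statements and their negations:
\begin{itemize}
\item bit $i$ of the name of $u$ is $1$, for $i\in[N]$;
\item the index of $u$ is $\kappa$;
\item $f_\kappa(u)=a$, for $a\in[d]$;
\item $g_\kappa(L)=a$, where $L$ is the layer of $u$, for $a\in\{1,2\}$.
\end{itemize}
Here $\kappa$ is supplied when the test is evaluated and is not part of its encoding. So we can take
\[\mu=\lceil\log(2(N+d+3))\rceil,\qquad K=N_0+d\mu+1.\]
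Since $N_0+dK\mu=\bigO(\log^2N)$, a sufficiently large constant $N$ satisfies $N_0+dK\mu\le N$. Fix such an $N$. There are now $\bigO(1)$ programs, and $|V|=\bigO(Mb)$.

The set $V$ does not depend on the functions $f_\kappa$ and $g_\kappa$, which we choose next.

\begin{lemma}\label{lem:hash}
For a suitable $b=\Theta(\log M)$ there are maps $f_\kappa\colon V\to[d]$ and maps $g_\kappa$ from the layers to $\{0,1,2\}$, for $\kappa\in[b]$, with the following properties.
\begin{enumerate}
\item On every set of at most $d$ vertices, some $f_\kappa$ is injective.
\item No $g_\kappa$ takes the values $1$ and $2$ on two consecutive layers of a block.
\item For distinct nonconsecutive layers $L,L'$ of a block, some $\kappa$ has $g_\kappa(L)=1$ and $g_\kappa(L')=2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose each $f_\kappa$ uniformly at random. For $g_\kappa$, give each layer the value $1$ independently with probability $1/2$. Give a remaining layer the value $2$ if no layer consecutive to it has value $1$, and $0$ otherwise. Property 2 holds. A given index meets a given requirement in 1 with probability at least $d^{-d}$, and in 3 with probability at least $1/16$. There are $\bigO((Mb)^d)$ requirements. The union bound applies if $b=\lceil c\log M\rceil$ for a large constant $c$.
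\end{proof}

\paragraph{Edges.}
Let $\alpha$ have rank $\gamma$ and index $\kappa$. Each of its $d$ lists defines a \emph{cell}. This is the set of vertices that have a rank $\delta$ with $\gamma\to\delta$ and pass all tests of the list relative to $\kappa$. The cell carries the tag of its list.

Let $v$ be a vertex of $\alpha$, and let $u$ be a vertex whose layer is joined to that of $v$. We insert the undirected edge $uv$ in each of the following cases:
\begin{enumerate}
\item[(E1)] $u$ belongs to $\alpha$, and the tags of $u$ and $v$ meet;
\item[(E2)] $u$ lies in a cell of $\alpha$ whose tag meets the tag of $v$;
\item[(E3)] $u$ lies in a blank cell of $\alpha$, and $u$ and $v$ are in the same block.
\end{enumerate}
This defines the \emph{program graph}. Its key property is that every nonedge has a certificate short enough to fit into another program.

\begin{lemma}\label{lem:separate}
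Let $x,y$ be distinct nonadjacent vertices. There are an index $\kappa$ and two lists of at most $K$ tests, fixing the header of $x$ and of $y$ respectively, with the following property. The sets $X$ and $Y$ of vertices that pass them relative to $\kappa$ satisfy $x\in X$ and $y\in Y$, are disjoint, and have no edge between them.
\end{lemma}
\begin{proof}
Start each list with the $N_0$ tests that fix the header.

Suppose that the layers of $x$ and $y$ are not joined. If their blocks differ, the kinds already exclude all edges. If the layers are equal, the kinds again exclude all edges, and tests on a suitable $f_\kappa$ make $X$ and $Y$ disjoint. If they are distinct layers of one block, use the tests $g_\kappa=1$ and $g_\kappa=2$ from Lemma~\ref{lem:hash}.

Suppose that the layers are joined. Their kinds differ, so $X$ and $Y$ are disjoint. If the ranks are distinct and not connected by an arc, there are no edges between $X$ and $Y$.

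If the ranks are equal, only (E1) can apply. If $x$ and $y$ belong to one cluster, their tags do not meet, and the headers suffice. Otherwise their indices or their programs differ. One test on the index or on a program bit, and its negation, ensure that no cluster meets both $X$ and $Y$.

By symmetry, it remains to treat an arc from the rank of $x$ to the rank of $y$. Let $\kappa$ be the index of $x$. Call a list in the program of $x$ \emph{relevant} if membership of $y$ in its cell would give an edge $xy$. Relevance depends only on the two headers. From each relevant list choose a test that $y$ fails. For $Y$, add the negations of these at most $d$ tests. For $X$, require index $\kappa$, and fix the at most $d\mu$ name bits in which the chosen tests are stored. Now each vertex of $Y$ fails a test in every relevant list of each vertex of $X$. Both lists have length at most $K$.
\end{proof}

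\subsection{Safe Clusters and Their Labels}

When a cluster $\alpha$ with disjoint cells is under discussion, a \emph{cell vertex} is a vertex in one of its cells. Its tag, sheets, and values are then understood to be those of its cell. Vertices of $\alpha$ keep their own tags; they are not cell vertices, since $\Gamma$ has no loops. A set lies in a sheet if all its vertices do. A \emph{ridge} of $\alpha$ is a clique of nonblank cell vertices with exactly one vertex in each block other than the home block.

The cluster $\alpha$ is \emph{safe} if the following hold in the program graph.
\begin{enumerate}
\item[(S1)] Its cells are disjoint. Cell vertices have only values of their layers, and they are blank in the home block.
\item[(S2)] The values of adjacent cell vertices differ by at most $1$ in each common sheet.
\item[(S3)] No facet consists entirely of cell vertices.
\item[(S4)] Each ridge lies in exactly one sheet. Two ridges whose union is a clique of size $d$ lie in the same sheet.
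\end{enumerate}
Let $G_\eps$ be the subgraph induced by the vertices of all safe clusters.

The clusters that meet a clique of $G_\eps$ have distinct ranks, and these ranks form a tournament in $\Gamma$. It has no directed triangle, so it is transitive. We call the cluster at its source the \emph{owner} of the clique. Every vertex of the clique belongs to the owner or is a cell vertex of the owner.

\begin{lemma}\label{lem:labels}
Each facet $F$ of $G_\eps$ lies in exactly one sheet of its owner. If $\lambda(F)$ is the value of the block-$1$ vertex of $F$ in that sheet, then $G_\eps$ is a configuration.
\end{lemma}
\begin{proof}
Let $\alpha$ own $F$. Since (E3) does not apply between blocks, the tag of any vertex of $F$ in $\alpha$ meets the tags of all other vertices of $F$. So none of them is blank, and by (S1) the vertex $z$ of $F$ in the home block belongs to $\alpha$.

If another vertex of $F$ belongs to $\alpha$, it lies in only one sheet, and all of $F$ shares that sheet. Otherwise $F\setminus\{z\}$ is a ridge and lies in exactly one sheet $s$. If $z$ lay only in the other sheet, the ridge would lie in that sheet too. So $z$ lies in $s$. In both cases,
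\begin{equation}\label{eq:sheet}
\text{$F\setminus\{z\}$ lies in exactly one sheet, and $F$ lies in that sheet.}
\end{equation}

Now let $F,F'$ be neighbors, with $F\setminus F'=\{x\}$ and $F'\setminus F=\{y\}$. Let $\alpha$ own $F\cup F'$. By (S3) both facets meet $\alpha$, so $\alpha$ owns both. We claim that their sheets agree.

If $x$ and $y$ are in the home block, this follows from~\eqref{eq:sheet}. Suppose they are not. If $x$ belongs to $\alpha$, it lies in only one sheet. Since $y$ is nonblank and adjacent to $x$, it lies in that sheet too, and hence so does $F'$. The same argument applies if $y$ belongs to $\alpha$. If $F\cap F'$ contains a vertex of $\alpha$ outside the home block, that vertex determines both sheets. In the remaining case, deleting the home vertex from $F$ and $F'$ leaves two ridges, and (S4) applies.

Across a rigid step the two facets share their block-$1$ vertex, so their labels agree. Across a soft step their labels are the values of $x$ and $y$ in the common sheet. These differ by at most $1$, by (E1), (E2), or (S2).
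\end{proof}

\subsection{The Extension Property}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
The configuration $G_\eps$ has $\bigO(M\log M)$ vertices. To show that it is generic, take a set $W$ of at most $d$ vertices and a prescribed extension by a vertex $z$. Let $z$ lie in layer $L$ of block $j$, and let $U\subseteq W$ be its prescribed neighborhood.

In all cases but the last we specify a safe cluster and take $z$ from it. Its rank is a common in-neighbor of the ranks in $W$. Thus $z\notin W$, the edges from $z$ to $W$ are determined by the cells of this cluster, and the cluster owns all new facets.

The cluster has one cell $Q_u\ni u$ for each $u\in U$, and the list of $Q_u$ fixes the header of $u$. So $Q_u$ has a single kind and contains no edge. Short lists are padded by repetition, and unused cells are made empty by contradictory tests. We use two ways of completing the lists.
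\begin{itemize}
\item For \emph{standard cells}, choose the index $\kappa$ so that $f_\kappa$ is injective on $W$, and add the test $f_\kappa(\cdot)=f_\kappa(u)$ for $Q_u$. These cells are disjoint and avoid $W\setminus U$.
\item To \emph{separate} a nonadjacent pair in $U$, take the index and their two lists from Lemma~\ref{lem:separate}, and add nothing to the other lists. We do this only when $U=W$.
\end{itemize}
Unspecified values are defaults. To \emph{install} a prescribed new facet in sheet $s$ means to give its block-$1$ vertex, or the cell of that vertex, the prescribed label as its value in sheet $s$. If the set in question is not a facet, installing it does nothing. Values from different blocks always differ by at most $1$, since one of them is $0$. Hence (S2) needs checking only for two cells in the same block.

\emph{Case 1: $U$ misses a block other than $j$.}
There are no new facets. Make a missing block other than $j$ the home block, and use standard cells. Put $z$ and all cells in sheet $0$ only. Default values of joined layers differ by at most $1$, which gives (S2) and the required edges. There are no cell vertices in the home block, which gives (S3). Conditions (S1) and (S4) are immediate.

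From now on $U$ meets all blocks other than $j$, so $|U|\in\{d-1,d\}$. In Cases 2 to 5 the home block is $j$. In Cases 2 to 4 the set $U$ misses block $j$, so (S3) is automatic.

\emph{Case 2: $U$ misses block $j$, and $|U|=d-1$ or $U$ is a clique.}
Use standard cells, put $z$ and all cells in sheet $0$ only, and install the new facets there. If there are two, they are neighbors. Across a rigid step their labels agree, so the assignments are consistent. Across a soft step their labels differ by at most $1$, which gives (S2). Conditions (S1) and (S4) are immediate.

In Cases 3 and 4, the set $U=W$ has size $d$, misses block $j$, and is not a clique. It has exactly two vertices $x,y$ in a common block.

\emph{Case 3: $x$ and $y$ are nonadjacent.}
Separate $x$ and $y$. Put $Q_x$ in sheet $0$ only, $Q_y$ in sheet $1$ only, and $z$ and the other cells in both sheets. Install $(U\setminus\{y\})\cup\{z\}$ in sheet $0$ and $(U\setminus\{x\})\cup\{z\}$ in sheet $1$. The cells are disjoint, and no two cell vertices in one block are adjacent. Every ridge meets $Q_x$ or $Q_y$, which determines its sheet. So the cluster is safe.

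\emph{Case 4: $x$ and $y$ are adjacent.}
After exchanging $x$ and $y$ if necessary, $U\setminus\{x\}$ contains a nonadjacent pair. Separate this pair. Put $Q_y$ in sheet $1$ only, the other cells in sheet $0$ only, and $z$ in both. The only possible new facet is $(U\setminus\{y\})\cup\{z\}$; install it in sheet $0$. The cells $Q_x$ and $Q_y$ have different kinds and no common sheet, so (S1) and (S2) hold. By the separation, no ridge meets $Q_y$. Thus all ridges lie in sheet $0$ only, and (S4) holds.

In the last two cases, $U=W$ has one vertex in each block. Let $y$ be its vertex in block $j$.

\emph{Case 5: $U$ is not a facet.}
Separate a nonadjacent pair in $U$. This gives (S3). Make $Q_y$ blank, put $z$ and the other cells in sheet $0$ only, and install $(U\setminus\{y\})\cup\{z\}$ there. There is one cell per block, so (S1), (S2), and (S4) hold. The edge $zy$ is supplied by (E3).

\emph{Case 6: $U$ is a facet.}
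Let $\alpha$ be its owner and $s$ its sheet. Take for $z$ a vertex of $\alpha$ in layer $L$ that lies in sheet $s$ only. Its value is the prescribed new label if $j=1$, and $0$ otherwise. The prescribed new facet is a neighbor of $U$, so the rule for labels ensures that the tag of $z$ meets that of $y$. It also meets the tags of the other vertices of $U$. Hence $z$ is adjacent to all of $U$, and it lies in a different layer from each of them. The new facet has owner $\alpha$ and sheet $s$. Its label is the prescribed one: by construction if $j=1$, and because it equals $\lambda(U)$ otherwise.
\end{proof}

\section{A Matching Lower Bound}

We compare generic configurations $G_1$ and $G_{-1}$. Formulas have no access to the labels. For the moment, they may use a unary predicate for each layer.

\begin{lemma}\label{lem:distinguish}
The logic $\Lk$ distinguishes $G_1$ from $G_{-1}$.
\end{lemma}
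\begin{proof}
Let $\sigma_t=(-1)^s$, where $s$ is the number of soft steps between $p_0$ and $p_t$. We construct formulas $\varphi_t(x_1,\dots,x_d)$ that define, in both graphs, the facets at $p_t$ with label $\sigma_t$. All facets at $p_0$ have label $1$, so $\varphi_0$ is quantifier free.

Let $F$ be a facet at $p_{t+1}$. One further variable suffices to say that $F$ has a neighbor satisfying $\varphi_t$. If the step is rigid, genericity shows that this holds exactly when $\lambda(F)=\sigma_t$. If the step is soft, it fails exactly when $\lambda(F)=-\sigma_t$. In either case we obtain $\varphi_{t+1}$.

By genericity, $G_\eps$ has facets at $p_e$, and all of them have label $\eps$. So $\exists x_1\cdots\exists x_d\,\varphi_e$ holds in exactly one of the two graphs.
\end{proof}

By Lemma~\ref{lem:path}, there is a soft step with at least $T=\Omega(M^d)$ soft steps on each side of it. Fix one and call it the \emph{cut}.

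\begin{lemma}\label{lem:game}
In the $k$-pebble game on $G_1$ and $G_{-1}$, Duplicator can avoid losing as long as Spoiler changes graphs fewer than $T$ times.
\end{lemma}
\begin{proof}
Duplicator maintains a partial isomorphism of layered graphs, so pebbled facets come in pairs. Call a pair \emph{matched} if its position is before the cut and its labels are equal, or its position is after the cut and its labels are negatives of each other. For every facet, the matching label is a permitted value in the other graph.

Suppose Spoiler lifts a pair of pebbles and chooses a vertex. If it is already pebbled, Duplicator answers with its partner. Otherwise she must extend a set of at most $d$ vertices. By genericity she can copy the layer and edges of Spoiler's vertex, with any labels on the new facets that respect the rules.

A set of at most $d+1$ vertices contains at most two facets. She labels the new facets one at a time. If a new facet has no neighbor among the pebbled facets labeled so far, she gives it the matching label. Otherwise she calls the pair of that neighbor the \emph{parent} of the new pair, and proceeds as follows.
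\begin{itemize}
\item Across a rigid step, she copies the parent's label in her graph.
\item Across a soft step, she uses the matching label if the rule permits it. Otherwise she uses $0$. If $0$ is not a value of the layer, she gives up.
\end{itemize}
She can give up only at $p_0$ or $p_e$. If the parent is matched and the step is not the cut, the new pair is matched.

Suppose she gives up. Trace the parents back to the most recent matched pair. In forward order, the resulting chain starts by crossing the cut and ends at $p_0$ or $p_e$. It therefore has at least $T+1$ soft steps, and in none of them was the matching label permitted.

Consider two successive soft steps of this chain. At the first, Duplicator uses label $0$ in the graph in which she is playing. The intervening rigid steps preserve the labels in both graphs. At the second, the parent's label in the graph in which she is now playing is nonzero, since $0$ is within distance $1$ of every value. So Spoiler has changed graphs in between. In total he has changed graphs at least $T$ times.
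\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:wl}]
Part (a) follows from Theorem~\ref{thm:upper}. For part (b), we remove the layer predicates. List the layers as $L_1,\dots,L_r$. Add to both graphs a path $a_1,\dots,a_r$, and join $a_i$ to all vertices of layer $L_i$. Attach one leaf to each $a_i$ and a second leaf to $a_1$. The graphs now have $\bigO(M\log M)$ vertices. Choose $M=\Theta(n/\log n)$ so that both have at most $n-k$ vertices, and pad them to size $n$ with isolated vertices.

By genericity, each old vertex has an old neighbor, so the attached leaves are the only vertices of degree $1$. With three variables one can therefore define the leaves, the path, its end $a_1$, each $a_i$ in turn, and each layer. By Lemma~\ref{lem:distinguish}, $\Lk$ distinguishes the uncolored graphs.

The strategy of Lemma~\ref{lem:game} extends to them. Duplicator copies moves on the path and its leaves, and answers isolated vertices by isolated vertices, respecting equality. Hence every distinguishing sentence has at least $T=\Omega((n/\log n)^d)$ alternations.

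Finally, if $R$ is the iteration number on this pair, then $R+d\ge T$. Together with Theorem~\ref{thm:upper}, this proves the corollary.
\end{proof}

\section{Conclusion}

For every fixed $k\ge3$, the worst-case quantifier depth and alternation number of $\Lk$ both have order $(n/\log n)^{k-1}$. Graphs are as hard in this respect as arbitrary relational structures. The nearly linear saving over the trivial bound that the algebraic method of~\cite{LPS} achieves thus requires counting, in every dimension.

We have not tried to optimize the dependence on $k$, and it would be interesting to know the right bounds when $k$ grows with $n$. Another question concerns formula size. The sentences of Lemma~\ref{lem:distinguish} are deep but have polynomial length. Other local rules for the hidden labels might force length exponential in $(n/\log n)^{k-1}$.

\begin{thebibliography}{99}\small
\bibitem{AHL} Y.~Anbalagan, H.~Huang, S.~Lovett, S.~Norin, A.~Vetta, and H.~Wu. Large supports are required for well-supported Nash equilibria. \emph{APPROX/RANDOM}, 2015.
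\bibitem{BGO} V.~B\'ar\'any, G.~Gottlob, and M.~Otto. Querying the guarded fragment. \emph{Log. Methods Comput. Sci.} 10, 2014.
\bibitem{Ber} C.~Berkholz. The propagation depth of local consistency. \emph{CP}, 2014.
\bibitem{BKV} C.~Berkholz, A.~Krebs, and O.~Verbitsky. Bounds for the quantifier depth in finite-variable logics: Alternation hierarchy. \emph{ACM Trans. Comput. Log.} 16, 2015. arXiv:1212.2747.
\bibitem{BN} C.~Berkholz and J.~Nordstr\"om. Near-optimal lower bounds on quantifier depth and Weisfeiler-Leman refinement steps. \emph{LICS}, 2016. arXiv:1608.08704.
\bibitem{Che} G.~Cherlin. Two problems on homogeneous structures, revisited. In \emph{Model Theoretic Methods in Finite Combinatorics}, AMS, 2011.
\bibitem{DN} S.~D\"oring and D.~Neuen. The classical Weisfeiler-Leman algorithm stabilizes in $O(n)$ rounds. arXiv:2609.17364, 2026.
\bibitem{Fag} R.~Fagin. Probabilities on finite models. \emph{J. Symbolic Logic} 41, 1976.
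\bibitem{Fur} M.~F\"urer. Weisfeiler-Lehman refinement requires at least a linear number of iterations. \emph{ICALP}, 2001.
\bibitem{GKV} E.~Gr\"adel, P.~Kolaitis, and M.~Vardi. On the decision problem for two-variable first-order logic. \emph{Bull. Symbolic Logic} 3, 1997.
\bibitem{GLN} M.~Grohe, M.~Lichter, and D.~Neuen. The iteration number of the Weisfeiler-Leman algorithm. \emph{LICS}, 2023.
\bibitem{GLNS} M.~Grohe, M.~Lichter, D.~Neuen, and P.~Schweitzer. Compressing CFI graphs and lower bounds for the Weisfeiler-Leman refinements. \emph{FOCS}, 2023. arXiv:2308.11970.
\bibitem{Imm} N.~Immerman. Upper and lower bounds for first order expressibility. \emph{J. Comput. System Sci.} 25, 1982.
\bibitem{KS} S.~Kiefer and P.~Schweitzer. Upper bounds on the quantifier depth for graph differentiation in first-order logic. \emph{Log. Methods Comput. Sci.} 15, 2019. arXiv:1605.03480.
\bibitem{LPS} M.~Lichter, I.~Ponomarenko, and P.~Schweitzer. Walk refinement, walk logic, and the iteration number of the Weisfeiler-Leman algorithm. \emph{LICS}, 2019. arXiv:1905.03008.
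\bibitem{Otto} M.~Otto. \emph{Bounded Variable Logics and Counting}. Lecture Notes in Logic 9, Springer, 1997.
\end{thebibliography}

\end{document}
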